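\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\mathcal{H}om}
\newcommand{\mumin}{\mu_{\min}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\numberwithin{equation}{section}

\title[Families of K3 type over general curves]{Arakelov inequalities and families of K3 type over general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen the Arakelov inequality for variations of Hodge structure of weight one and two by taking into account the number of moduli of the base curve.
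We deduce the optimal bound on this number for variations of K3 type with unipotent local monodromy, in every rank.
In particular, semi-stable families of K3 surfaces or hyperk\"ahler manifolds over a very general pointed curve of positive genus are isotrivial.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$, let $D\subset C$ consist of $n$ points, and put $U=C\setminus D$.
We assume throughout that
$$
\kappa:=2g-2+n>0 .
$$
By a \emph{variation} on $U$ we mean a polarized real variation of Hodge structure $\VV$ of weight $w\ge1$, with Hodge types $(p,q)$ satisfying $p,q\ge0$ and with quasi-unipotent local monodromy.
We write $h=h^{w,0}$ for the rank of its top Hodge bundle and $d$ for the degree of that bundle, see Section \ref{subsec:higgs}.
The number $d$ is rational, and it is an integer if the local monodromy is unipotent.
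For $w\le 2$, the Arakelov inequality reads
\begin{equation}\label{eq:arakelov}
d\le \frac{wh}{2}\,\kappa ,
\end{equation}
see \cite{Fa}, \cite{Del}, \cite{JZ}, \cite{VZ}.
We say that $\VV$ is of \emph{K3 type} if $w=2$ and $h=1$.
Families of K3 surfaces for which (\ref{eq:arakelov}) is an equality were studied by Sun, Tan and Zuo \cite{STZ}.

Which families exist over a very general pointed curve?
Landesman and Litt \cite{LL} proved that an integral variation on such a curve has finite monodromy if its rank is less than $2\sqrt{g+1}$.
This excludes non-isotrivial families of K3 surfaces when $g\ge 110$.
It leaves the question open in smaller genus, even for families without singular fibres.
In any genus, it says nothing about variations of K3 type of large rank.

In this paper we answer the question for variations of K3 type with unipotent local monodromy, for all genera and all ranks.
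We obtain the answer from a refinement of (\ref{eq:arakelov}), which involves the following notion.

\begin{defn}\label{def:moduli}
A variation $\VV$ on $U$ \emph{moves with $m$ moduli} if there are
\begin{itemize}
\item a holomorphic family of smooth $n$-pointed curves $(\CC,\DD)\to B$ over a polydisc of dimension $m$, with central fibre $(C,D)$ and with injective Kodaira--Spencer map $T_0B\to H^1(C,T_C(-D))$;
\item a polarized real variation of Hodge structure on $\CC\setminus\DD$ which restricts to $\VV$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:arakelov}
Let $\VV$ be a variation with $h>0$ which moves with $m$ moduli, and put
$$
\kappa_m:=\max\left\{\kappa-m,\ \frac{\kappa}{m+1}\right\}.
$$
\begin{enumerate}
\item If $w\le 2$, then $d\le \frac{wh}{2}\,\kappa_m$.
\item In every weight, $d< wh\,\kappa_m$.
\end{enumerate}
\end{thm}

For $m=0$, the first statement is (\ref{eq:arakelov}).
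For $m=3g-3+n$ we have $\kappa_m\le1$, and so $d$ is bounded independently of $g$, of $n$ and of the rank of $\VV$.
For K3 type, we obtain the following.

\begin{thm}\label{thm:K3}
Let $\VV$ be a variation of K3 type and of rank $r$, with non-constant period map, which moves with $m$ moduli.
\begin{enumerate}
\item If the local monodromy is unipotent, then
$$
m\le 2g-2+n-d\le 2g-3+n .
$$
If moreover $d\ge2$ and $m=2g-2+n-d$, then $\VV$ is the sum of a variation of rank three and a unitary variation of type $(1,1)$.
\item For arbitrary quasi-unipotent local monodromy, $m\le 2g-6+n+r$.
\end{enumerate}
For all $g$ and $n$ and all integers $1\le d\le\kappa$, there is a variation as in (1) with $m=2g-2+n-d$.
\end{thm}

Algebraic families over a very general member of a family of curves move with that member.
This gives the following consequences.

\begin{cor}\label{cor:K3}
Let $(C,D)$ be a very general point of an irreducible subvariety $Z\subset M_{g,n}$.
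\begin{enumerate}
\item Assume $\dim Z\ge 2g-2+n$.
Then every integral variation of K3 type on $U$ with unipotent local monodromy has finite monodromy.
Every smooth projective family of K3 surfaces or hyperk\"ahler manifolds over $U$ with unipotent local monodromy on $H^2$ is isotrivial.
\item Assume $Z=M_{g,n}$.
Then every smooth projective family of hyperk\"ahler manifolds over $U$ with $b_2\le g+3$ is isotrivial, whatever its local monodromy.
For K3 surfaces this applies as soon as $g\ge19$.
\end{enumerate}
\end{cor}

Part (1) covers semi-stable families, and in particular families that are smooth over $C$.
Its assumption holds for $Z=M_{g,n}$ exactly if $g\ge1$.
It also holds for much smaller loci, such as the hyperelliptic locus in $M_g$.

\begin{cor}\label{cor:height}
Let $(C,D)$ be a very general point of $M_{g,n}$.
The stable Faltings height $d$ of an abelian scheme of relative dimension $h$ over $U$ satisfies
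$$
d\le \frac h2\cdot\frac{2g-2+n}{3g-2+n}.
$$
In particular, over a very general projective curve of genus $g\ge2$, abelian schemes of relative dimension at most three are isotrivial, and a Kodaira fibration with fibres of genus $h$ has signature less than $4h/3$.
\end{cor}

For $g=0$, the powers of the Legendre family give equality.

Let us point out what we do not prove.
We do not improve the bound of \cite{LL} on the rank of an arbitrary variation.
We also do not decide which very general pointed curves of genus at most $18$ carry a non-isotrivial family of K3 surfaces with non-unipotent local monodromy.

As in \cite{LL}, we compare the semi-stability of the Higgs bundle of $\VV$, due to Simpson \cite{Si}, with first order deformations of the curve.
Landesman and Litt bound the gaps between the Harder--Narasimhan slopes of a general isomonodromic deformation, and they use Clifford's theorem to bound ranks.
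We work instead with the logarithmic tangent bundle of the total space $\CC$, restricted to $C$.
It acts on the Higgs bundle, and an elementary argument shows that its quotients have slope at least $-\kappa_m$, see Proposition \ref{prop:quotients}.
Using positivity of the tangent bundle of a total space along a fibre is an idea that goes back to Clemens, Ein and Voisin, see \cite{Vo}.
The passage from slopes to Arakelov inequalities, through the Higgs subsheaf generated by a subbundle of the top Hodge bundle, follows Viehweg and Zuo \cite{VZ}.

\section{Preliminaries}

\subsection{Slopes}\label{subsec:slopes}
For a non-zero vector bundle $A$ on a smooth projective curve, $\mumin(A)$ denotes the smallest slope of a non-zero quotient bundle.
We put $\mumin(0)=+\infty$.
In characteristic zero,
$$
\mumin(A\otimes A')=\mumin(A)+\mumin(A')\quad\text{and}\quad \mumin(f^*A)=\deg(f)\,\mumin(A)
$$
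for every finite morphism $f$ of smooth curves, see \cite[Sections 3.1 and 3.2]{HL}.
For $x\in\R$, we write $A_{>x}$ and $A_{\ge x}$ for the steps of the Harder--Narasimhan filtration which collect the slopes $>x$ and $\ge x$, respectively.

\subsection{The Higgs bundle of a moving variation}\label{subsec:higgs}
Let $\VV$ and $(\CC,\DD)\to B$ be as in Definition \ref{def:moduli}.
The bundle $T:=T_{\CC}(-\log\DD)|_C$ sits in an exact sequence
\begin{equation}\label{eq:T}
0\longrightarrow T_C(-D)\longrightarrow T\longrightarrow T_0B\otimes\OO_C\longrightarrow 0,
\end{equation}
whose connecting homomorphism is the Kodaira--Spencer map.
It has rank $m+1$ and degree $-\kappa$.

\subsubsection{}
There is a connected finite \'etale cover of $U$ on which the local monodromy of $\VV$ is unipotent.
Indeed, for $n>0$ the group $\pi_1(U)$ is free, hence residually a finite $p$-group for each prime $p$, and the loops around the punctures are non-trivial.
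So it has finite quotients in which the orders of these loops are divisible by any given integer.

Since $\pi_1(U)=\pi_1(\CC\setminus\DD)$, this cover extends to a finite cover $(\CC',\DD')\to(\CC,\DD)$ of families of smooth pointed curves, ramified only over $\DD$.
Let $f\colon (C',D')\to (C,D)$ be its central fibre.
Then $T_{\CC'}(-\log\DD')|_{C'}=f^*T$.
If the local monodromy is already unipotent, we take $f=\mathrm{id}$.
\emph{From now on, degrees and slopes of sheaves on $C'$ are divided by $\deg f$.}

\subsubsection{}
By the nilpotent orbit theorem, the Hodge filtration extends to a filtration by subbundles of Deligne's canonical extension over $\CC'$.
This is due to Schmid \cite{Sch}; see \cite{De} for variations without integral structure.
Let $E=\bigoplus E^{p,q}$ be the restriction of the associated graded bundle to $C'$.
We put
$$
F:=E^{w,0}\quad\text{and}\quad d:=\deg F .
$$
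The number $d$ depends only on $\VV$.
The polarization identifies $E^{q,p}$ with the dual of $E^{p,q}$.
By Griffiths transversality on the total space, the logarithmic connection induces $\OO_{C'}$-linear maps
$$
\theta\colon E^{p,q}\otimes f^*T\longrightarrow E^{p-1,q+1}.
$$
Their restriction $\theta_C$ to $f^*(T_C(-D))=T_{C'}(-D')$ is the usual Higgs field of $f^*\VV$.
A \emph{Higgs subsheaf} is a subsheaf of $E$ which is preserved by $\theta_C$.

\begin{thm}[Simpson \cite{Si}]\label{thm:simpson}
Every Higgs subsheaf $G\subset E$ satisfies $\deg G\le0$.
If $G$ is graded and $\deg G=0$, then over $C'\setminus D'$ both $G$ and its orthogonal complement for the Hodge metric come from complex subvariations of $f^*\VV_\C$.
\end{thm}

We will use the following consequence.
The subsheaf $\bigoplus_{p<w}E^{p,q}$ is a Higgs subsheaf of degree $-d$.
Hence $d\ge0$, and $d=0$ forces the top Hodge bundle to be flat.
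For weight one and for K3 type, the top Hodge bundle determines the Hodge filtration.
In these cases, $d>0$ unless the period map is constant.

\subsection{Spreading out}

\begin{lem}\label{lem:spread}
Let $(C,D)$ be a very general point of an irreducible subvariety $Z\subset M_{g,n}$ of dimension $m$.
Let $\VV$ be either $R^w\pi_*\R$ for a smooth projective morphism $\pi\colon X\to U$, or a polarized integral variation of K3 type on $U$.
Then $\VV$ moves with $m$ moduli.
\end{lem}

\begin{proof}
In both cases the local monodromy is quasi-unipotent \cite[Lemma 4.5]{Sch}.

For each lattice $\Lambda$ of signature $(2,r-2)$, choose a torsion-free normal subgroup $\Gamma_\Lambda\subset \mathrm{O}(\Lambda)$ with finite quotient $G_\Lambda$.
The quotient $S_\Lambda$ of the period domain by $\Gamma_\Lambda$ is quasi-projective \cite{BB} and carries a $G_\Lambda$-equivariant tautological variation.
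An integral variation of K3 type on $U$ with fibre $\Lambda$ amounts to a $G_\Lambda$-torsor over $U$ and an equivariant holomorphic map from it to $S_\Lambda$.
This map is algebraic by Borel's theorem \cite{Bo}.

There is a countable algebraically closed field $k\subset\C$ over which $Z$ and all $S_\Lambda$ with their group actions are defined.
Being very general, $(C,D)$ lies on no proper closed $k$-subvariety of $Z$.
The pointed curve, together with $\pi$ or with the torsor and its map to $S_\Lambda$, has a model over a finitely generated $k$-subalgebra $R\subset\C$.
After localizing, $R$ is smooth over $k$ and the model is a family of objects of the same kind.
Thus $\VV$ extends to a polarized variation on the family of punctured curves over $Y=\operatorname{Spec}(R\otimes_k\C)$.

The inclusion $R\subset \C$ is a point $y\in Y$ which is generic over $k$, and the image of $Y$ in $M_{g,n}$ has the same closure as $Z$.
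By generic smoothness, the Kodaira--Spencer map at $y$ has rank $m$.
We take for $B$ a small $m$-dimensional polydisc through $y$ which is transversal to its kernel.
\end{proof}

\section{Quotients of the tangent bundle of the total space}

\begin{lem}\label{lem:subsheaf}
Let $K\subset\OO_C^{\oplus m}$ be a subsheaf of rank $k$ with $H^0(C,K)=0$.
Then $\deg K\le -k$.
\end{lem}

\begin{proof}
Some coordinate projection $\OO_C^{\oplus m}\to\OO_C^{\oplus k}$ is injective on $K$ at the generic point, hence everywhere.
The cokernel $Q$ of $K\to\OO_C^{\oplus k}$ is a torsion sheaf of length $-\deg K$.
Since $H^0(C,K)=0$, the map $\C^k\to H^0(C,Q)$ is injective, and so $Q$ has length at least $k$.
\end{proof}

\begin{prop}\label{prop:quotients}
Let $I$ be a quotient bundle of $T$ of rank $s\ge1$.
If the induced map $T_C(-D)\to I$ is non-zero, then
\begin{equation}\label{eq:quotient}
\deg I\ge m+1-s-\kappa .
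\end{equation}
Otherwise, $\deg I\ge0$.
In particular, $\mumin(T)\ge-\kappa_m$.
\end{prop}

\begin{proof}
If $T_C(-D)$ maps to zero, then $I$ is globally generated by (\ref{eq:T}), and so $\deg I\ge0$.

Assume that it does not, and let $K$ be the kernel of $T\to I$.
Then $K\cap T_C(-D)=0$, so that $K$ embeds into $T_0B\otimes\OO_C$.
The line bundle $T_C(-D)$ has negative degree and the connecting homomorphism of (\ref{eq:T}) is injective.
Hence $H^0(C,T)=0$, and therefore $H^0(C,K)=0$.
Lemma \ref{lem:subsheaf} gives $\deg K\le-(m+1-s)$.
Since $\deg I=-\kappa-\deg K$, this proves (\ref{eq:quotient}).

The slope of $I$ is thus at least
$$
\frac{m+1-\kappa}{s}-1,\qquad\text{where } 1\le s\le m+1 .
$$
This expression is monotone in $s$.
Its values at $s=1$ and $s=m+1$ are $m-\kappa$ and $-\kappa/(m+1)$, and the smaller of the two is $-\kappa_m$.
\end{proof}

\begin{rem}
The proof shows that $T$ is stable if $m\ge\kappa$.
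For instance, the tangent bundle of the universal curve of genus $g\ge2$ is stable on every smooth fibre.
\end{rem}

\section{Variations of rank three with many moduli}

The examples below are branched hyperbolic structures.
We deform them by the classical operation of moving branch points, see e.g.\ \cite{CDF}.

\begin{prop}\label{prop:examples}
For every $(C,D)$ and every integer $1\le d\le\kappa$, there is a variation of K3 type and of rank three on $U$, with unipotent local monodromy and with top Hodge bundle of degree $d$, which moves with $\kappa-d$ moduli.
\end{prop}

\begin{proof}
Put $m=\kappa-d$ and choose distinct points $x_1,\dots,x_m\in U$.
Since $2-2g-n+m=-d<0$, Heins' theorem \cite{He} provides a conformal hyperbolic metric with cusps at $D$ and cone angle $4\pi$ at each $x_j$.
Its developing map is a holomorphic map $\varphi\colon\widetilde U\to\bbH$ from the universal cover to the upper half-plane.
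It is equivariant for a representation of $\pi_1(U)$ in $\mathrm{PSL}_2(\R)\simeq\mathrm{SO}(2,1)^\circ$, which is parabolic at the punctures.
Its critical points are the preimages of the $x_j$, and they are simple.
As $\bbH$ is a component of the period domain of signature $(2,1)$, we obtain a variation $\VV$ of K3 type and of rank three with unipotent local monodromy.

Consider the map of line bundles
$$
\theta_C\colon T_C(-D)\longrightarrow \Hom(F,E^{1,1}).
$$
Over $U$ it is the differential of $\varphi$, so it has simple zeros at the $x_j$ and no others.
Near a cusp we may assume $\varphi=\frac{1}{2\pi i}\log q$ for a local coordinate $q$.
There $F$ is generated by $e^{\varphi N}v$, where $N$ is the logarithm of the monodromy and $N^2v\ne0$, and $E^{1,1}$ is generated by the class of $e^{\varphi N}Nv$.
So $\theta_C$ does not vanish at the cusps.
Since $E^{1,1}$ is self-dual, we get $\deg F=\kappa-m=d$.

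Choose disjoint coordinate discs $\{|z_j|<1\}$ around the points $x_j$, such that a branch of $\varphi$ is given by $z_j^2$ in a suitable coordinate on $\bbH$.
Let $B=\{t\in\C^m\mid |t_j|<1/8\}$.
For $t\in B$, remove the discs $\{|z_j|\le1/2\}$ from $C$ and glue in the discs $\{\zeta_j\in\C\mid |\zeta_j^2+t_j|<1\}$ by means of
$$
\zeta_j=z_j\sqrt{1-t_j/z_j^2},\qquad 1/2<|z_j|<1 .
$$
This defines a holomorphic family of smooth pointed curves over $B$ with central fibre $(C,D)$.
Since $\zeta_j^2+t_j=z_j^2$, the formula $\zeta_j^2+t_j$ extends $\varphi$ to an equivariant holomorphic map on the universal cover of $\CC\setminus\DD$.
Thus $\VV$ extends to a variation on $\CC\setminus\DD$.

Let finally $\xi\in T_0B$ lie in the kernel of the Kodaira--Spencer map, so that it lifts to $\tilde\xi\in H^0(C,T)$.
The derivative of the period map along $\tilde\xi$ is a section of the line bundle $\Hom(F,E^{1,1})$ of degree $-d<0$, hence it vanishes.
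Its value at $x_j$, where $\zeta_j=0$, is the $j$-th coordinate of $\xi$.
Therefore $\xi=0$.
\end{proof}

\begin{rem}
These variations are in general not integral.
However, the leading term $2g$ in Theorem \ref{thm:K3}(1) is also optimal for families of K3 surfaces.
Let $C_0$ be a projective curve of genus $g_0\ge 2$ with a non-isotrivial smooth family of K3 surfaces, such as a family of Kummer surfaces over a compact Shimura curve.
The double covers of $C_0$ of genus $g\ge 2g_0-1$ carry such a family as well, and they have $2g+2-4g_0$ moduli.
\end{rem}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:arakelov}]
For a subbundle $A\subset F$ and $0\le k\le w$, let $I_k(A)\subset E^{w-k,k}$ be the image of $A\otimes (f^*T)^{\otimes k}$ under the $k$-th iterate of $\theta$.
Then $\bigoplus_kI_k(A)$ is a Higgs subsheaf.
By Proposition \ref{prop:quotients} and Section \ref{subsec:slopes},
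\begin{equation}\label{eq:Ik}
\mumin(I_k(A))\ge\mumin(A)-k\kappa_m .
\end{equation}
Let $a_1\ge\dots\ge a_h$ be the Harder--Narasimhan slopes of $F$, each repeated according to the rank of its graded piece.
Thus $d=\sum a_i$.

We first prove (2).
Take $A=F_{\ge a_1}$.
If $a_1\ge w\kappa_m$, then $\deg A>0$, and $\deg I_k(A)\ge0$ for all $k$ by (\ref{eq:Ik}).
This contradicts Theorem \ref{thm:simpson}.
Hence $a_1<w\kappa_m$, and so $d<wh\kappa_m$.

Now let $w\le2$ and put $c=w\kappa_m/2>0$.
We claim that, for every $t\ge0$,
\begin{equation}\label{eq:tails}
\sum_{a_i>c+t}a_i\ \le\ \sum_{a_i<c-t}a_i .
\end{equation}
Put $A=F_{>c+t}$ and $A'=F_{\ge c-t}$.
By (\ref{eq:Ik}) we have $\mumin(I_w(A))>t-c$, and hence $\mumin(I_w(A)\otimes A')>0$.
The pairing $I_w(A)\otimes A'\to\OO_{C'}$ given by $E^{0,w}=F^\vee$ is therefore zero, that is,
$$
I_w(A)\subset (F/A')^\vee .
$$
So we obtain a Higgs subsheaf
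$$
G=A\oplus(F/A')^\vee\ \ \text{if }w=1,\qquad G=A\oplus I_1(A)\oplus(F/A')^\vee\ \ \text{if }w=2 .
$$
If $w=2$, then $c=\kappa_m$, and (\ref{eq:Ik}) shows $\deg I_1(A)\ge0$.
In both cases, $\deg G\le 0$ gives $\deg A\le\deg(F/A')$, which is (\ref{eq:tails}).

We multiply (\ref{eq:tails}) by $c/(c+t)^2$ and integrate over $t\ge0$.
Since $\int_0^u c\,(c+t)^{-2}\,dt=u/(c+u)$, we get
$$
\sum_{a_i>c}(a_i-c)\ \le\ \sum_{a_i<c}\frac{a_i}{2c-a_i}\,(c-a_i)\ \le\ \sum_{a_i<c}(c-a_i).
$$
Hence $d=\sum a_i\le hc$, which proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Here $F$ is a line bundle, $E^{0,2}=F^\vee$, and $d>0$.
Consider the map
$$
f^*T\longrightarrow\Hom(F,E^{1,1})
$$
induced by $\theta$.
Over $C'\setminus D'$ it is pulled back from $U$.
Its kernel is saturated, and so it equals $f^*K$ for a subbundle $K\subset T$.
Put $I=T/K$ and let $s$ be its rank.
Since the period map is not constant, $T_C(-D)\to I$ is non-zero, and we have $1\le s\le r-2$.

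The image of $F\otimes f^*T$ in $E^{1,1}$ is isomorphic to $F\otimes f^*I$.
So
$$
G=F\oplus(F\otimes f^*I)\oplus F^\vee\subset E
$$
is a Higgs subsheaf of degree $sd+\deg I$.
By (\ref{eq:quotient}) and Theorem \ref{thm:simpson},
\begin{equation}\label{eq:K3}
m+1-\kappa+s(d-1)\ \le\ \deg G\ \le\ 0 .
\end{equation}
As $d>0$, this gives $m+1-\kappa<s\le r-2$.
Hence $m\le\kappa+r-4$, which is (2).

If the local monodromy is unipotent, then $d$ is an integer, so $d\ge1$ and $s(d-1)\ge d-1$.
Now (\ref{eq:K3}) gives $m\le\kappa-d$.

Suppose in addition that $d\ge2$ and $m=\kappa-d$.
Then (\ref{eq:K3}) forces $s=1$ and $\deg G=0$.
By Theorem \ref{thm:simpson}, the orthogonal complement of $G$ is a complex subvariation $\WW\subset\VV_\C$ of type $(1,1)$ and of rank $r-3$.
If $\WW\ne\overline\WW$, then $\WW+\overline\WW$ is the whole $(1,1)$-part of $\VV_\C$, which is therefore flat.
So is its orthogonal complement, and then $\theta_C=0$, a contradiction.
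Hence $\WW$ is real, and we obtain the decomposition asserted in (1).

The last statement of the theorem is Proposition \ref{prop:examples}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
By Lemma \ref{lem:spread}, an integral variation of K3 type on $U$ moves with $\dim Z$ moduli.
In case (1), its period map is constant by Theorem \ref{thm:K3}(1).
Its monodromy then preserves a lattice and a positive definite form, so it is finite.

For a smooth projective family of hyperk\"ahler manifolds, we apply this to the primitive part of $H^2$, which is of K3 type and has rank $r=b_2-1$.
If its period map is constant, the family is isotrivial by the local Torelli theorem \cite{Be}.
This proves (1).

In case (2), a non-isotrivial family satisfies $3g-3+n\le 2g-6+n+r$ by Theorem \ref{thm:K3}(2).
This means $b_2\ge g+4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:height}]
The stable Faltings height is the degree $d$ of the top Hodge bundle of the variation on $H^1$.
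By Lemma \ref{lem:spread}, this variation moves with $m=3g-3+n$ moduli.
Since $m+1\ge\kappa$, we have $\kappa_m=\kappa/(3g-2+n)$, and the inequality is Theorem \ref{thm:arakelov}(1).

For $n=0$, the number $d$ is an integer and $d\le h(g-1)/(3g-2)<h/3$.
If $h\le3$, then $d=0$ and the abelian scheme is isotrivial.
Finally, the signature of a Kodaira fibration equals $4d$, where $d$ is the height of its relative Jacobian.
\end{proof}

\begin{thebibliography}{CDF}

\bibitem[BB]{BB} W.~Baily and A.~Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann.\ of Math.\ \textbf{84} (1966), 442--528.

\bibitem[Be]{Be} A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J.\ Differential Geom.\ \textbf{18} (1983), 755--782.

\bibitem[Bo]{Bo} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J.\ Differential Geom.\ \textbf{6} (1972), 543--560.

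\bibitem[CDF]{CDF} G.~Calsamiglia, B.~Deroin and S.~Francaviglia, \emph{Branched projective structures with Fuchsian holonomy}, Geom.\ Topol.\ \textbf{18} (2014), 379--446.

\bibitem[Del]{Del} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr.\ Math.\ \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem[Den]{De} Y.~Deng, \emph{On the nilpotent orbit theorem of complex variations of Hodge structure}, Forum Math.\ Sigma \textbf{11} (2023).

\bibitem[Fa]{Fa} G.~Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent.\ Math.\ \textbf{73} (1983), 337--347.

\bibitem[He]{He} M.~Heins, \emph{On a class of conformal metrics}, Nagoya Math.\ J.\ \textbf{21} (1962), 1--60.

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[JZ]{JZ} J.~Jost and K.~Zuo, \emph{Arakelov type inequalities for Hodge bundles over algebraic varieties. I}, J.\ Algebraic Geom.\ \textbf{11} (2002), 535--546.

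\bibitem[LL]{LL} A.~Landesman and D.~Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J.\ Amer.\ Math.\ Soc.\ \textbf{37} (2024), 683--729.

\bibitem[Sch]{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent.\ Math.\ \textbf{22} (1973), 211--319.

\bibitem[Si]{Si} C.~Simpson, \emph{Harmonic bundles on noncompact curves}, J.\ Amer.\ Math.\ Soc.\ \textbf{3} (1990), 713--770.

\bibitem[STZ]{STZ} X.~Sun, S.-L.~Tan and K.~Zuo, \emph{Families of K3 surfaces over curves reaching the Arakelov--Yau type upper bounds and modularity}, Math.\ Res.\ Lett.\ \textbf{10} (2003), 323--342.

\bibitem[VZ]{VZ} E.~Viehweg and K.~Zuo, \emph{Numerical bounds for semi-stable families of curves or of certain higher-dimensional manifolds}, J.\ Algebraic Geom.\ \textbf{15} (2006), 771--791.

\bibitem[Vo]{Vo} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J.\ Differential Geom.\ \textbf{44} (1996), 200--213.

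\end{thebibliography}

\end{document}
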